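\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{state}{Theorem}
\theoremstyle{remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\fa{\mathfrak a}
\def\fu{\mathfrak u}
\def\fl{\mathfrak l}
\def\tg{\widetilde{\mathfrak g}}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cP{\mathcal P}
\def\hv{h^\vee}
\def\a{\alpha}
\def\th{\theta}
\def\l{\lambda}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Div}{Div}

\begin{document}
\title[]{Current algebras in two variables and the dual Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra. In \cite{ion1,ion2} Ion derives the generalized exponents of small representations from the Fourier coefficients of the degenerate Cherednik kernel. He finds that these coefficients are governed by the \emph{co-length} $\ell^*(\l)$, the least number of roots whose sum is $\l$.

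Kernels of this kind are Euler characteristics of current algebras $\g\otimes A$. If $A$ is free on one odd generator, the chains form $S(\g)$ and one meets Kostant's generalized exponents. For $A=\C[x]$ the cohomology was computed by Garland and Lepowsky \cite{GL}. One even and one odd generator give the full Cherednik kernel, and the cohomology was computed by Fishel, Grojnowski and Teleman \cite{FGT} in their proof of the strong Macdonald conjecture of Hanlon and Feigin \cite{hanlon,feigin}. In each case the invariant part is a free algebra, as predicted by cyclic homology \cite{LQ,tsygan}.

For two even generators the prediction is known to fail (see \cite{FGT,teleman2}). We determine the exact degree in which it first fails, for every $\g$, and compute the cohomology up to that point. The deciding input is an inequality between co-length and the Casimir eigenvalue. As a consequence we prove the conjecture of Cachazo, Douglas, Seiberg and Witten in all types.

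\begin{convention}
The invariant form on $\g$ is normalized so that the highest root $\th$ has $(\th,\th)=2$. The dual Coxeter number is $\hv=1+(\rho,\th)$. The \emph{bidegree} $(a,b)$ records the degrees in $x$ and in $y$, and \emph{degree} alone means (co)homological degree. Cochains are the bigraded duals of chains.
\end{convention}

On $\g[x,y]=\g\otimes\C[x,y]$ consider the polynomial-valued $2$-cocycle
$$
(uf,vg)\mapsto (u,v)\,(\partial_xf\,\partial_yg-\partial_yf\,\partial_xg),\qquad u,v\in\g,\quad f,g\in\C[x,y].
$$
Write it as $S(x,y)=\sum_{i,j\geq1}S_{ij}\,x^{i-1}y^{j-1}$. Each $S_{ij}$ is a cocycle relative to $\g$, of degree $2$ and bidegree $(i,j)$. Let $\cP$ be the polynomial ring on symbols $S_{ij}$. The prediction of cyclic homology is that $\cP\to H^*(\g[x,y],\g)$ is an isomorphism.

\begin{state}\label{state1}
Let $I\subset\cP$ be the ideal generated by the coefficients of $S(x,y)^{\hv}$. The map $\cP\to H^*(\g[x,y],\g)$ vanishes on $I$. The induced map
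$$
\cP/I\longrightarrow H^*(\g[x,y],\g)
$$
is
\begin{enumerate}
\item[i)] bijective in degrees less than $2\hv$ and injective in degree $2\hv$;
\item[ii)] bijective in all degrees, in each bidegree $(a,b)$ with $\min(a,b)\leq\hv$.
\end{enumerate}
\end{state}

Thus the prediction holds through degree $2\hv-1$ and fails in degree $2\hv$. For $\mathfrak{sl}_n$ this is about twice the general stable range of Loday and Quillen. For the exceptional algebras, where there is no large rank limit, we know of no earlier result beyond the lowest degrees.

Let $X$ and $Y$ be two generic odd elements of $\g$, so that their coordinates generate $\Lambda(\g^*\oplus\g^*)$. Let $\mathcal R$ be the quotient of this exterior algebra by the components of $[X,X]$, $[X,Y]$ and $[Y,Y]$. Put $S=(X,Y)$.

\begin{state}\label{state2}
For every simple Lie algebra $\g$ we have $\mathcal R^\g=\C[S]/(S^{\hv})$.
\end{state}

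This was conjectured in \cite{CDSW}. It was proved there for $\mathfrak{sl}_n$, by Witten \cite{witten} for the other classical algebras, and by Etingof and Kac \cite{EK} for $G_2$. Kumar \cite{kumar} proved uniformly that $S$ generates $\mathcal R^\g$. What we add are the assertions $S^{\hv-1}\neq0$ and $S^{\hv}=0$. To our knowledge they had no uniform proof, and for $F_4$, $E_6$, $E_7$, $E_8$ they had been examined only by computer \cite{CF}.

Let $R$ be the root system and $r$ its rank. The two-variable counterpart of the Cherednik kernel is
$$
K(q,t)=\prod_{\a\in R^+}(1-e^\a)\prod_{\substack{i,j\geq0\\(i,j)\neq(0,0)}}\Big((1-q^it^j)^r\prod_{\a\in R}(1-q^it^je^\a)\Big).
$$
We write $\CT$ for the coefficient of $e^0$.

\begin{state}\label{state3}
In $\Z[[q,t]]$ we have
$$
\CT K(q,t)\equiv\Big(1-\frac{(qt)^{\hv}}{(1-q)(1-t)}\Big)\prod_{i,j\geq1}\frac1{1-q^it^j}\pmod{(qt)^{\hv+1}}.
$$
\end{state}

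The method also applies to nontrivial representations. Let $V_\l$ be the irreducible representation of highest weight $\l$, with character $\chi_\l$, and put
$$
\kappa(\l)=\frac{(\l,\l+2\rho)}{2\hv},\qquad E_\l(q,t)=\frac{\CT(\chi_\l K(q,t))}{\CT K(q,t)}.
$$
The series $E_\l$ is the analogue of the polynomial of generalized exponents. The role of the harmonic polynomials is played by the homology of $\tg_+$. Here $\tg$ is the central extension of $\g[x,y]$ defined by $S(x,y)$, and $\tg_+$ is the kernel of evaluation at the origin, $\tg\to\g$.

\begin{state}\label{state4}
Let $b<\hv$. If $V_\l$ occurs in $H_*(\tg_+)$ in bidegree $(a,b)$, then
$$
a\leq\kappa(\l)+\frac{b\,((\l,\th)+b-1)}{\hv}.
$$
The coefficient of $t^b$ in $E_\l(q,t)$ is a polynomial in $q$ whose degree obeys the same bound.
\end{state}

We outline the argument. The chains of $\tg$ of $y$-degree $k$ form a complex of modules over the symmetric polynomials in $k$ variables. This complex factorizes where points separate, so by induction its homology, in the range considered, lives on the small diagonal. Local cohomology and the co-length inequality of Section \ref{alcoves} then force a new class to have $x$-degree less than $k$, with a single exception that comes from the weight $\hv\th$. Exchanging $x$ and $y$ returns such a class to a case already treated.

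The use of factorization is in the spirit of \cite{BD}. Proposition \ref{kunneth} is a form of a theorem of Teleman \cite{teleman1}, which we prove by Demazure's method \cite{demazure}. The relation $S^{\hv}=0$ is obtained separately in Section \ref{relation}, from Kumar's work and a formula of Lam and Shimozono. The non-vanishing of $S^{\hv-1}$ uses neither.

\section{Alcoves and co-length}\label{alcoves}

\subsection{Alcove weights} Fix a Cartan subalgebra $\h$ and simple roots $\a_1,\dots,\a_r$. The hyperplanes $(\nu,\a)\in\hv\Z$, $\a\in R$, cut $\h^*_{\mathbb R}$ into open alcoves. The affine Weyl group permutes the alcoves simply transitively and preserves the weight lattice. It is generated by $s_1,\dots,s_r$ and
$$
s_0(\nu)=s_\th(\nu)+\hv\th.
$$
The fundamental alcove is given by $(\nu,\a_i)>0$ and $(\nu,\th)<\hv$. The only weight it contains is $\rho$, so each alcove contains exactly one weight.

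\begin{Def}
A dominant weight $\l$ is an alcove weight if $\l+\rho$ lies in an alcove. Its length is the number of hyperplanes separating $\rho$ from $\l+\rho$:
$$
\ell(\l)=\sum_{\a\in R^+}\big\lfloor(\l+\rho,\a)/\hv\big\rfloor.
$$
\end{Def}

Put $\fa=\g[x]$ and $\fu=x\g[x]$.

\begin{Thm}[Garland--Lepowsky \cite{GL}]\label{GLthm}
The $\g$-module $H_*(\fu)$ is the direct sum of the $V_\l$, one for each alcove weight $\l$. The summand $V_\l$ has degree $\ell(\l)$ and $x$-degree $\kappa(\l)$.
\end{Thm}

\subsection{Co-length} A positive root $\a\neq\th$ has $(\a,\th)\in\{0,1\}$, and the sum of $(\a,\th)$ over $R^+$ is $2\hv-2$. Hence the roots with $(\a,\th)=1$ form $\hv-2$ pairs $\{\a,\th-\a\}$. Also $\hv\th$ is an alcove weight, with
\begin{equation}\label{extreme}
\ell(\hv\th)=2\hv-2,\qquad\kappa(\hv\th)=2\hv-1.
\end{equation}

\begin{Prop}\label{colength}
Let $\l$ be an alcove weight, and let $m\geq2$ be an integer with $\ell^*(\l)\leq m$. Assume that $m\leq\hv$ or that $\ell(\l)\leq2\hv-2$. Then
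$$
\kappa(\l)<2m-1,
$$
unless $m=\hv$ and $\l=\hv\th$.
\end{Prop}
\begin{proof}
The weight $\l+2\rho$ is dominant and regular, so among the roots and $0$ its scalar product is largest at $\th$ and only there. Writing $\l$ as a sum of at most $m$ roots gives
\begin{equation}\label{casbound}
2\hv\kappa(\l)\leq m\big((\l,\th)+2\hv-2\big),
\end{equation}
with equality only for $\l=m\th$.

Suppose $m\leq\hv$. Since $(\l,\th)\leq2m$, we obtain
$$
\kappa(\l)\leq\frac{m(m+\hv-1)}{\hv}=2m-1-\frac{(m-1)(\hv-m)}{\hv},
$$
and the claim follows.

Suppose $m>\hv$, so that $\ell(\l)\leq2\hv-2$. If $(\l+\rho,\th)\geq3\hv$, then $\th$ contributes at least $3$ to $\ell(\l)$, and each pair $\{\a,\th-\a\}$ contributes at least $2$. This would give $\ell(\l)\geq2\hv-1$. Therefore $(\l+\rho,\th)\leq3\hv-1$, that is, $(\l,\th)\leq2\hv$. Now \eqref{casbound} gives $\kappa(\l)\leq2m-m/\hv<2m-1$.
\end{proof}

\begin{Lm}\label{outside}
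There is an alcove weight $\l$ with $\ell(\l)=\hv$ and $(\l+\rho,\th)>2\hv$.
\end{Lm}
\begin{proof}
Move from a generic point of the fundamental alcove in the direction $\th$. The ray stays in the dominant chamber and meets the hyperplane $(\nu,\th)=2\hv$ at a point $\nu$ lying on no other hyperplane. Positive roots orthogonal to $\th$ take values in $(0,\hv)$ at $\nu$. The two roots of a pair $\{\a,\th-\a\}$ take positive values with sum $2\hv$, so exactly one of these values exceeds $\hv$. The alcove just beyond $\nu$ therefore has length $2+(\hv-2)$.
\end{proof}

\section{Evaluation modules}

\subsection{Notation} Every module below is a sum of finite dimensional $\g$-modules. We write $C(\,\cdot\,)$ for Chevalley--Eilenberg chains, and a Lie algebra in a subscript denotes coinvariants. For an $\fa$-module $N$ the relative complex is
$$
C(\fa,\g;N)=(\Lambda(\fa/\g)\otimes N)_\g=C(\fu;N)_\g.
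$$
It is exact in $N$. The diagonal embedding of the pair $(\fa,\g)$ induces coassociative chain maps
$$
\Delta:C(\fa,\g;N'\otimes N'')\to C(\fa,\g;N')\otimes C(\fa,\g;N''),
$$
which are compatible with translations of $x$. For a finite dimensional $\g$-module $V$, let $V(z)$ be the $\fa$-module obtained by evaluation at $x=z$.

\begin{Lm}\label{filtration}
Let $A$ be a commutative Noetherian $\C$-algebra, and let $N$ be a finitely generated $A$-module with an $A$-linear action of $\fa$. Then $C(\fa,\g;N)$ has an increasing exhaustive filtration, indexed by $\Z_{\geq0}$, whose associated graded complex is homotopy equivalent over $A$ to
$$
\bigoplus_\l(V_\l\otimes N)_\g.
$$
The sum is over alcove weights, and $V_\l$ has degree $\ell(\l)$ and $x$-degree $\kappa(\l)$. In particular, the total homology is finitely generated over $A$.
\end{Lm}
\begin{proof}
Filter by the $x$-degree of the factor $\Lambda\fu$. The part of the differential that comes from the action on $N$ lowers it, so the associated graded complex is $(C(\fu)\otimes N)_\g$. Apply Theorem \ref{GLthm}. The sum is finite because $N$ has finitely many isotypic components.
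\end{proof}

\subsection{The K\"unneth formula}
\begin{Prop}\label{kunneth}
Let $N'$ and $N''$ be tensor products of evaluation modules, with no point used by both. Then $\Delta$ is a quasi-isomorphism.
\end{Prop}
\begin{proof}
By coassociativity it is enough to split off one point at a time. After a translation we may assume that $N'=V(0)$ and that $N=N''$ is supported at nonzero points. Then $N$ is a module over $\g[x,x^{-1}]$.

Let $e_i,f_i$, $1\leq i\leq r$, be Chevalley generators of $\g$. Put $e_0=f_\th x$, $f_0=e_\th x^{-1}$ and $\a_0=-\th$. Let $\n\subset\fa$ be the sum of $\fu$ and the positive root spaces of $\g$. For $J\subsetneq\{0,\dots,r\}$, let $\fl_J$ be the reductive algebra generated by $\h$ and the $e_i,f_i$ with $i\in J$. Then $\n=\n_J\ltimes\fu_J$, where $\n_J=\n\cap\fl_J$ and $\fu_J$ is the sum of the remaining affine root spaces of $\n$. The algebra $\fl_J$ normalizes $\fu_J$ and acts on it locally finitely and semisimply. The coproduct gives an $\fl_J$-equivariant chain map
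$$
\Delta_J:C(\fu_J;N)\to C(\fu_J)\otimes C(\fu_J;N)_{\fl_J}.
$$
Let $K_J$ be its cone.

We have $C(\n;N)=C(\n_J;C(\fu_J;N))$. Consider the projection
$$
\pi_J:C(\n;N)_\h\to C(\fu_J;N)_{\fl_J}
$$
that kills all terms with a factor from $\n_J$. It is a quasi-isomorphism. Indeed, by Kostant's theorem \cite{kostant}, the zero weight occurs in the $\n_J$-homology of an irreducible $\fl_J$-module only when the module is trivial, and then once, in degree $0$. Moreover $(1\otimes\pi_J)\Delta_\emptyset$ is the map induced by $\Delta_J$ on $\n_J$-chains. Since complexes of semisimple modules split, there is an isomorphism of $\h$-modules
\begin{equation}\label{cones}
H_*(K_\emptyset)\cong H_*\big(\n_J;H_*(K_J)\big).
\end{equation}

Take $J=\{i\}$. For an irreducible $\fl_J$-module of lowest weight $\mu$, the homology of $\C e_i$ has the two distinct weights $\mu$ and $\mu-(\mu,\a_i^\vee)\a_i+\a_i$. Subtracting them from $\rho$ gives $\rho-\mu$ and $s_i(\rho-\mu)$. This includes $i=0$, because $\rho-s_\th\rho=(\hv-1)\th$. By \eqref{cones}, the set
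$$
\{\rho-\mu~|~\mu\text{ is a weight of }H_*(K_\emptyset)\}
$$
is stable under $s_0,\dots,s_r$ and contains no point fixed by one of them. If it is not empty, it meets the open fundamental alcove, so it contains $\rho$.

However, $\Delta_\emptyset$ is a quasi-isomorphism in weight zero. To see this, apply $\pi_{\{1,\dots,r\}}$ with trivial coefficients: Theorem \ref{GLthm} gives $H_*(\n)_\h=H_*(\fu)_\g=\C$. So the counit on the first factor is a quasi-isomorphism in weight zero, and its composite with $\Delta_\emptyset$ is the identity.

Hence $K_\emptyset$ is acyclic. By \eqref{cones}, so is $K_{\{1,\dots,r\}}$. Tensoring $\Delta_{\{1,\dots,r\}}$ with $V$ and taking $\g$-coinvariants gives $\Delta$.
\end{proof}

\section{The central extension}

\subsection{Symmetric polynomials}\label{setup} Let $\Omega=\C[x,y]\,dx\wedge dy$, where $dx\wedge dy$ has bidegree $(1,1)$. Then $\tg=\g[x,y]\oplus\Omega$, with $\Omega$ central and
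$$
[uf,vg]=[u,v]fg+(u,v)\,df\wedge dg.
$$
We have $\tg=\fa\ltimes\m$, where $\m=\bigoplus_{i\geq1}\m_i$ and
$$
\m_i=\g[x]\,y^i\oplus\C[x]\,y^{i-1}dx\wedge dy.
$$
Each $\m_i$ is a free $\C[x]$-module on which $\fa$ acts $\C[x]$-linearly. The second summand is a trivial submodule, with quotient $\g[x]$.

Let $M_k$ be the part of $C(\m)$ of $y$-degree $k$, and let $M_k^m$ be its term of degree $m$. For a finite dimensional $\g$-module $V$, the part of $C(\tg,\g;V)=(V\otimes C(\tg_+))_\g$ of $y$-degree $k$ is
$$
C_k(V)=C(\fa,\g;V(0)\otimes M_k).
$$
We write $C_k$ when $V=\C$. These complexes are graded by $x$-degree, which we indicate by a subscript on homology.

Vector fields act on $\tg$ by derivations. The commuting fields $p_j=x^jy\partial_y$ kill $\fa$ and act on $\m_i$ by $ix^j$. The module $M_k^m$ is the space of signed $S_m$-coinvariants of
\begin{equation}\label{terms}
\bigoplus_{i_1+\dots+i_m=k}\m_{\bf i},\qquad\m_{\bf i}=\m_{i_1}\otimes\dots\otimes\m_{i_m}.
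\end{equation}
The summand $\m_{\bf i}$ is free over $\C[x_1,\dots,x_m]$, and $p_j$ acts on it by $\sum_l i_lx_l^j$.

Let $\Div_k$ be the space of effective divisors of degree $k$ on the affine line. Its coordinate ring is the ring $A_k=\C[p_1,\dots,p_k]$ of symmetric polynomials in $k$ variables. Letting $p_j$ act as the $j$-th power sum makes $C_k(V)$ a complex of graded $A_k$-modules. On $\m_{\bf i}$ this structure comes from the finite map
$$
\mathbb A^m\to\Div_k,\qquad(x_1,\dots,x_m)\mapsto\sum_l i_l[x_l].
$$
By Lemma \ref{filtration}, applied to each $M_k^m$, the homology of $C_k(V)$ is finitely generated over $A_k$.

\subsection{Local cohomology} Let $\p=(p_1,\dots,p_k)$. For a complex $C$ of $A_k$-modules, let $\Gamma C$ be its tensor product with the \v Cech complex of $p_1,\dots,p_k$. There is a spectral sequence
\begin{equation}\label{ss}
H^i_\p(H_n(C))\Longrightarrow H_{n-i}(\Gamma C),
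\end{equation}
whose differentials map subquotients of $H^i_\p(H_n)$ to subquotients of $H^{i+s}_\p(H_{n+s-1})$, $s\geq2$.

\begin{Prop}\label{local}
Fix $k\geq1$ and integers $n,a$. Call a pair $(\l,j)$ admissible if $\l$ is an alcove weight, $0\leq j\leq k$, and
$$
\ell(\l)=n,\qquad(V\otimes V_\l\otimes\g^{\otimes j})_\g\neq0,\qquad a\leq\kappa(\l)-j.
$$
\begin{enumerate}
\item[(a)] If there is no admissible pair, then $H_n(\Gamma C_k(V))_a=0$.
\item[(b)] If $(\l,k)$ is the only admissible pair and $a=\kappa(\l)-k$, then $H_n(\Gamma C_k(V))_a$ has dimension at most $\dim(V\otimes V_\l\otimes\g^{\otimes k})_\g$.
\end{enumerate}
\end{Prop}
\begin{proof}
Filter $C_k(V)$ by $m$, and then as in Lemma \ref{filtration}. The functor $\Gamma$ is exact and commutes with unions. So it suffices to bound the contributions of the modules $(V\otimes V_\l\otimes M_k^m)_\g$, placed in degree $\ell(\l)+m$.

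As a module over $\g$ and $A_k$, the sum \eqref{terms} is a direct sum of modules
$$
\g^{\otimes j}\otimes\C[x_1,\dots,x_m],\qquad j\leq m\leq k,
$$
generated in $x$-degree $m-j$, one unit for each factor $dx\wedge dy$. The local cohomology of $\C[x_1,\dots,x_m]$ is concentrated in cohomological degree $m$. Its $x$-degrees are at most $-m$, and the part of $x$-degree $-m$ is one-dimensional. Such a module therefore contributes only in degree $\ell(\l)$ and in $x$-degrees at most $\kappa(\l)-j$. This proves (a). If $j=k$, then $m=k$ and all $i_l=1$, and there is just one such summand. This proves (b).
\end{proof}

\subsection{Factorization}
\begin{Prop}\label{factor}
Let $D'\in\Div_{k'}$ and $D''\in\Div_{k''}$ have disjoint supports, with $k''\geq1$. If $V$ is nontrivial, assume also that $D''$ avoids $0$. If $D'+D''$ lies in the support of $H_n(C_{k'+k''}(V))$, then for some $n'+n''=n$ the divisor $D'$ lies in the support of $H_{n'}(C_{k'}(V))$ and $D''$ lies in the support of $H_{n''}(C_{k''})$.
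\end{Prop}
\begin{proof}
Put $k=k'+k''$. Let $U\subset\Div_{k'}\times\Div_{k''}$ be the affine open set of all pairs that satisfy the hypotheses. Addition $U\to\Div_k$ is \'etale. We write $|_U$ for pullback to $U$, which is exact. The coproduct of $C(\m)$ and the map $\Delta$ give maps
$$
C_k(V)|_U\xrightarrow{\ \delta\ }C(\fa,\g;V(0)\otimes M_{k'}\otimes M_{k''})|_U\xrightarrow{\ \Delta\ }\big(C_{k'}(V)\otimes C_{k''}\big)|_U.
$$
They are linear over $\C[U]$, because each $p_j$ is a coderivation. It is enough to show that both are quasi-isomorphisms.

Fix ${\bf i}$ as in \eqref{terms}. For $L\subset\{1,\dots,m\}$ with $\sum_{l\in L}i_l=k'$, let $U_L\subset\mathbb A^m$ be the open set where
$$
\Big(\sum_{l\in L}i_l[x_l],\ \sum_{l\notin L}i_l[x_l]\Big)\in U.
$$
The natural map $\bigsqcup_LU_L\to\mathbb A^m\times_{\Div_k}U$ is a bijective morphism of schemes \'etale over $\mathbb A^m$, so it is an isomorphism. Hence $\m_{\bf i}|_U=\bigoplus_L\m_{\bf i}|_{U_L}$. After summing over ${\bf i}$ and taking signed $S_m$-coinvariants, this identification is the shuffle coproduct $M_k|_U\to(M_{k'}\otimes M_{k''})|_U$. Thus $\delta$ is an isomorphism.

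For $\Delta$, use finite filtrations and pass to direct summands. This replaces $M_{k'}$ and $M_{k''}$ by tensor products of modules $\g[x_l]$ and $\C[x_l]$, and $U$ by an affine open set $U_L$. The cone of $\Delta$ is then a bounded below complex of free $\C[U_L]$-modules. Its homology is finitely generated by Lemma \ref{filtration}. Its fibers at closed points are acyclic by Proposition \ref{kunneth}. Nakayama's lemma, applied to the lowest nonzero homology group, shows that the cone is acyclic.
\end{proof}

\subsection{Vanishing} Put $d=2\hv-1$. Let $H_n(a,b)$ be the part of $H_n(\tg,\g)$ of bidegree $(a,b)$. Exchanging $x$ and $y$ is an automorphism of $\tg$, so
\begin{equation}\label{swap}
H_n(a,b)\cong H_n(b,a).
\end{equation}

\begin{Thm}\label{vanishing}
Let $(a,b)\neq(0,0)$, and assume that $n\leq d$ or $\min(a,b)\leq\hv$. Then $H_n(a,b)=0$, unless $n=d$ and $\min(a,b)\geq\hv$. In that case $\dim H_d(a,b)\leq1$.
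\end{Thm}
\begin{proof}
By \eqref{swap} it suffices to treat $b=k$ under the assumption
\begin{equation}\label{range}
n\leq d\quad\text{or}\quad k\leq\hv.
\end{equation}
We use induction on $k$. The case $k=0$ is Theorem \ref{GLthm}. For $k\geq1$ we prove at the same time, for all $n$, the statement
\begin{enumerate}
\item[$(*)$] a divisor in the support of $H_n(C_k)$ has at most $n/d$ distinct points.
\end{enumerate}

\emph{Step 1: supports.} A divisor with at least two distinct points is a sum of two disjoint nonzero divisors. Proposition \ref{factor} and induction give $(*)$ for such a divisor. If $k\leq\hv$, they show that it lies in the support of no $H_n(C_k)$, since $C_{k''}$ is acyclic for $0<k''<\hv$.

Now fix $n$ satisfying \eqref{range} and put $H=H_n(C_k)$. By the above, $H$ is supported on the line of one-point divisors. Moreover, for $s\geq2$ the divisors in the support of $H_{n+s-1}(C_k)$ have at most $s$ distinct points. This is clear if $k\leq\hv$, and for $n\leq d$ it follows from $(n+s-1)/d\leq s$. That support therefore has dimension at most $s$, and Grothendieck's vanishing theorem gives
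$$
H_\p^{s+1}(H_{n+s-1}(C_k))=0.
$$
So no differential of \eqref{ss} leaves $H^1_\p(H)$, and none can enter it. Hence $H^1_\p(H)$ is a graded subquotient of $H_{n-1}(\Gamma C_k)$.

\emph{Step 2: translations.} The field $\partial_x$ acts locally nilpotently on $C_k$, and $[\partial_x,p_1]=y\partial_y$ acts by $k$. It follows that $p_1$ is injective on $H$. Indeed, if $p_1v=0$ and $\partial_x^{j+1}v=0$, then $0=\partial_x^{j+1}p_1v=(j+1)k\,\partial_x^jv$, so $v=0$ by descending induction. Put $\overline H=H/p_1H$. Then
\begin{equation}\label{sum}
\dim H_n(a,k)=\sum_{a'\leq a}\dim\overline H_{a'}.
\end{equation}
The module $\overline H$ is supported at $\p$, and $H^0_\p(H)=0$. The long exact sequence of local cohomology for multiplication by $p_1$ embeds $\overline H_a$ in $H^1_\p(H)_{a-1}$. By Step 1,
\begin{equation}\label{prim}
\dim\overline H_a\leq\dim H_{n-1}(\Gamma C_k)_{a-1}.
\end{equation}

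\emph{Step 3: co-length.} Suppose that $\overline H_a\neq0$ for some $a\geq k$. By \eqref{prim} and Proposition \ref{local} there is an admissible pair $(\l,j)$ for $n-1$ and $a-1$. Every such pair satisfies
\begin{equation}\label{chain}
\ell(\l)=n-1,\qquad\ell^*(\l)\leq j\leq k,\qquad\kappa(\l)\geq a+j-1\geq2j-1.
\end{equation}

If $j\leq1$, then $\kappa(\l)\leq j$, so $a=k=1$. But in bidegree $(1,1)$ the complex is the isomorphism $(\g x\otimes\g y)_\g\to\C\,dx\wedge dy$, which has no homology. Hence $j\geq2$.

By \eqref{range}, Proposition \ref{colength} applies with $m=j$, and it gives $j=\hv$ and $\l=\hv\th$. Comparing \eqref{extreme} with \eqref{chain}, we find $a=k=\hv$ and $n=d$. The module $V_{k\th}$ is self-dual and occurs once in $\g^{\otimes k}$, so Proposition \ref{local}(b) gives $\dim\overline H_a\leq1$.

Thus $\overline H_a=0$ for all $a\geq k$, with one possible exception, of dimension one, at $a=k=\hv$ and $n=d$.

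\emph{Step 4: symmetry.} For $a<k$ the assertion about $H_n(a,k)$ follows from \eqref{swap} and induction. For $a\geq k$, equation \eqref{sum} and Step 3 give
$$
\dim H_n(a,k)=\dim H_n(k-1,k),
$$
except that one may have to add $1$ when $k=\hv$ and $n=d$. The right-hand side is zero if $n\neq d$ or $k\leq\hv$, and is at most $1$ otherwise. This proves the assertion for $k$. In particular $H_n(C_k)=0$ for $n<d$, which is $(*)$ for one-point divisors.
\end{proof}

\section{Cohomology}

\subsection{Comparison} Let $\mathcal A$ be the algebra of cochains of $\g[x,y]$ relative to $\g$. The cocycles $S_{ij}$ define a map of differential graded algebras $\cP\to\mathcal A$. Let $N$ be its cone, so that there are exact sequences
\begin{equation}\label{les}
H^{n-1}(N)\to\cP^n\to H^n(\g[x,y],\g)\to H^n(N)\to\cP^{n+1}.
\end{equation}

\begin{Prop}\label{compare}
Assume that $n\leq d$ or $\min(a,b)\leq\hv$. Then $H^n(N)$ vanishes in bidegree $(a,b)$, unless $n=d$ and $\min(a,b)\geq\hv$. In that case it has dimension at most one.
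\end{Prop}
\begin{proof}
The relative cochain complex of $\tg$ is the Koszul complex of the elements $S_{ij}$ on $\mathcal A$, which computes $\mathcal A\otimes^L_\cP\C$. Hence the cohomology of $N\otimes^L_\cP\C$ is the part $H^+$ of $H^*(\tg,\g)$ of nonzero bidegree.

Write $N\simeq N\otimes_\cP^L\cP$ and filter the second factor by powers of the augmentation ideal. The filtration is finite in each bidegree. It shows that $H^*(N)$ is a subquotient of $H^+\otimes\cP$, compatibly with all gradings. Each $S_{ij}$ raises the degree by $2$ and both entries of the bidegree by at least $1$. By Theorem \ref{vanishing}, only $H^+\otimes1$ contributes in the stated range, and the claim follows.
\end{proof}

\begin{Lm}\label{diagonal}
The part of $H^{a+b}(\g[x,y],\g)$ of bidegree $(a,b)$ is the part of $\mathcal R^\g$ of degree $a$ in $X$ and $b$ in $Y$. Under this identification $S_{11}$ is $S$, up to sign.
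\end{Lm}
\begin{proof}
A cochain of this degree and bidegree involves only the generators dual to $\g x$ and $\g y$, which are the coordinates of $X$ and $Y$. It is closed. A cochain of degree $a+b-1$ involves exactly one generator dual to $\g x^2$, $\g xy$ or $\g y^2$. The differentials of these generators are, up to nonzero scalars, the components of $[X,X]$, $[X,Y]$ and $[Y,Y]$.
\end{proof}

Proposition \ref{compare} and \eqref{les} show that $\cP^{d-1}$ embeds in cohomology. So we already know that $S^{\hv-1}\neq0$ in $\mathcal R$.

\subsection{The relation}\label{relation} Let $\mathrm{Gr}$ be the affine Grassmannian of the simply connected group with Lie algebra $\g$. It is homotopy equivalent to the based loop group of the compact form. The Hopf algebra $H^*(\mathrm{Gr},\C)$ is a polynomial ring on primitive classes $u_1,\dots,u_r$, where $u_1$ has degree $2$ and the others have larger degree.

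The Schubert cells are indexed by the dominant alcoves, and hence by the alcove weights. Let $\xi_\l\in H_{2\ell(\l)}(\mathrm{Gr})$ be the Schubert classes and $\sigma_\l$ the dual basis. Put $\xi=\xi_\th$, the class of the Schubert curve. We use two known results.

\begin{Thm}[Kumar {\cite[\S\S2--3]{kumar}}]\label{kumarthm}
There is a surjective homomorphism of graded algebras $\psi:H^*(\mathrm{Gr},\C)\to\mathcal R^\g$ such that
\begin{enumerate}
\item[(a)] $\psi(\sigma_\l)=0$ whenever $(\l+\rho,\th)>2\hv$;
\item[(b)] $\psi(u_i)=0$ for $i\geq2$.
\end{enumerate}
\end{Thm}

Kumar identifies the invariants of $\Lambda(\g^*\oplus\g^*)/([X,X],[Y,Y])$ with the cohomology of the union of the Schubert cells with $(\l+\rho,\th)<2\hv$. This gives $\psi$ and (a). Concretely, $\psi$ restricts cocycles of $\g[z,z^{-1}]$ to $\g z\oplus\g z^{-1}$. Part (b) is the main step in his proof that $S$ generates: for $i\geq2$ the transgression formula for $u_i$ \cite[\S4.11]{PS} has a bracket in every term.

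\begin{Thm}[Lam--Shimozono \cite{LS}]\label{LSthm}
The Pontryagin product $\xi\cdot\xi_\l$ is a linear combination, with strictly positive coefficients, of all the $\xi_\mu$ such that $\ell(\mu)=\ell(\l)+1$ and the alcoves of $\l+\rho$ and $\mu+\rho$ share a wall.
\end{Thm}

\begin{Prop}\label{nil}
We have $S^{\hv}=0$ in $\mathcal R$.
\end{Prop}
\begin{proof}
Put $k=\hv$ and take $\l$ as in Lemma \ref{outside}. A minimal gallery from the fundamental alcove to the alcove of $\l+\rho$ stays in the dominant chamber. So Theorem \ref{LSthm} gives $\langle\sigma_\l,\xi^k\rangle>0$.

Cap product with a primitive class is a derivation of the Pontryagin ring. For $i\geq2$, cap product with $u_i$ kills $\xi$ for reasons of degree, and so it kills $\xi^k$. Thus $\xi^k$ pairs to zero with the ideal $(u_2,\dots,u_r)$, and $\sigma_\l$ does not lie in that ideal. Consequently
$$
\sigma_\l\equiv c\,u_1^k\pmod{u_2,\dots,u_r},\qquad c\neq0.
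$$
By Theorem \ref{kumarthm}, $\psi(u_1)^k=0$. Since $\psi$ is onto, $S$ is a multiple of $\psi(u_1)$.
\end{proof}

\subsection{Proof of Theorem \ref{state1}} By Lemma \ref{diagonal} and Proposition \ref{nil}, the class of $S_{11}^{\hv}$ is zero. The fields $\partial_x$ and $\partial_y$ act by derivations on $\mathcal A$ and on $\cP$, compatibly. The coefficient of $x^iy^j$ in $S(x,y)^{\hv}$ is a nonzero multiple of $\partial_x^i\partial_y^j(S_{11}^{\hv})$. So $I$ maps to zero.

These coefficients give a nonzero element of the kernel in $\cP^{d+1}$ in each bidegree $(a,b)$ with $\min(a,b)\geq\hv$. By \eqref{les}, this kernel is the image of $H^d(N)$. Proposition \ref{compare} then shows that $H^d(N)\to\cP^{d+1}$ is injective and that its image is the part of $I$ of degree $d+1$. Since $d$ is odd, $\cP^d=0$, and hence $H^d(\g[x,y],\g)=0$. All other groups $H^n(N)$ in the range of Proposition \ref{compare} vanish, so both i) and ii) follow from \eqref{les}. \qed

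\subsection{Proof of Theorem \ref{state2}} By Theorem \ref{kumarthm}, $S$ generates $\mathcal R^\g$. By Lemma \ref{diagonal} and Theorem \ref{state1}, $S^{\hv-1}\neq0$ and $S^{\hv}=0$. \qed

\subsection{Proof of Theorem \ref{state3}} By Weyl's formula, $\CT K(q,t)$ is the bigraded Euler characteristic of $\mathcal A$. The congruence concerns only the bidegrees with $\min(a,b)\leq\hv$, where Theorem \ref{state1} ii) applies. In those bidegrees $I$ is spanned by the coefficients of $S(x,y)^{\hv}$, and $\cP/I$ is concentrated in even degrees. Its Hilbert series agrees there with the right-hand side. \qed

\subsection{Proof of Theorem \ref{state4}} The case $b=0$ is Theorem \ref{GLthm}. Let $0<b<\hv$ and $V=V_\l^*$, so that $H_*(C_b(V))$ is the multiplicity space of $V_\l$ in $y$-degree $b$.

A divisor other than $b[0]$ has the form $k'[0]+D''$, where $D''\neq0$ avoids $0$. By Theorem \ref{vanishing}, $C_{b-k'}$ is acyclic. So Proposition \ref{factor} shows that $H_*(C_b(V))$ is supported at $\p$, and by \eqref{ss} it equals $H_*(\Gamma C_b(V))$.

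If it is nonzero in $x$-degree $a$, Proposition \ref{local} gives $j\leq b$ and a constituent $V_\mu$ of $V_\l\otimes\g^{\otimes j}$ with $a\leq\kappa(\mu)-j$. Since $\mu$ is dominant and $\mu\leq\l+j\th$,
$$
a\leq\kappa(\l+j\th)-j=\kappa(\l)+\frac{j\,((\l,\th)+j-1)}{\hv}.
$$
The right-hand side is nondecreasing in the integer $j\geq0$, which proves the bound.

The Euler characteristic of the multiplicity space of $V_\l^*$ in $H_*(\tg_+)$ is
$$
\CT(\chi_\l K(q,t))\prod_{i,j\geq1}(1-q^it^j).
$$
By Theorem \ref{state3} it is congruent to $E_\l(q,t)$ modulo $t^{\hv}$. The bound is the same for $V_\l$ and $V_\l^*$, so the last assertion follows. \qed

\medskip
For example, let $\l=\th$ and $\hv\geq7$. The bound reads $a\leq1+b(b+1)/\hv$. It gives $a\leq1$ for $b\leq1$, and $a<b$ for $2\leq b\leq\hv-3$. By the symmetry in $x$ and $y$, only the bidegrees $(1,0)$, $(0,1)$ and $(1,1)$ can occur with $\min(a,b)\leq\hv-3$. Computing these directly, we get
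$$
E_\th(q,t)\equiv-q-t+\varepsilon\,qt\pmod{(qt)^{\hv-2}},
$$
where $\varepsilon=\dim\operatorname{Hom}_\g(\g,\g\otimes\g)-1$ is $1$ in type $A$ and $0$ otherwise.

\end{document}
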